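\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\su}{\subseteq}
\newcommand{\hM}{\widehat{M}}

\begin{document}

\title[Families of immersions]{Families of immersions of surfaces into aspherical 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any family of null-homotopic immersions of a closed orientable surface into an aspherical orientable 3-manifold can be deformed so that no self intersection of codimension greater than one occurs, and that this property characterizes asphericity. In all dimensions, we show that families of immersions into Euclidean space can be deformed to have multiplicity bounded independently of the number of parameters.
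\end{abstract}

\maketitle

\section{Introduction}

A generic regular homotopy of a surface in a 3-manifold passes through four types of unstable self intersection. Max and Banchoff \cite{MB} showed that one of them, the quadruple point, occurs in every sphere eversion. Counting these events leads to the finite order invariants studied by Goryunov \cite{Go} and Nowik \cite{N1,N2,N3}. In \cite{N4} Nowik classified the order one invariants of null-homotopic immersions into aspherical 3-manifolds. His main step is to show that the codimension one strata, counted modulo the relations coming from codimension two, add up to zero along every loop of immersions.

A generic family with $k$ parameters can meet strata of every codimension up to $k$, and can have points with $k+3$ sheets. Which of these strata are forced by the topology of the space of immersions? Multiple points have been studied up to cobordism, where the source may change \cite{KS,Ec,C}, and up to regular homotopy in a range of dimensions \cite{Sa}. Spaces of immersions of bounded multiplicity have been studied by manifold calculus \cite{DT,AS}. We know of no earlier result that limits the self intersections independently of the number of parameters.

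We prove that in the setting of \cite{N4} no stratum of codimension greater than one is forced. Every family, with any number of parameters, can be deformed so that the four events of a generic regular homotopy are its only unstable self intersections (Theorem \ref{main}). In particular at most four sheets pass through any point. This is an analogue, for self intersections, of Igusa's theorem that higher singularities of smooth functions are unnecessary \cite{I}. Asphericity is exactly the right hypothesis: in every other orientable 3-manifold there are families which force arbitrarily many sheets through a point (Theorem \ref{conv}).

We then show that a bound on the multiplicity holds in all dimensions (Theorem \ref{gen}). For example, any family of immersions of a closed manifold into $\R^m$, in positive codimension, can be deformed to have multiplicity at most $3m^3$.

For surfaces, the proof combines the Smale-Hirsch Theorem with the configuration space model for mapping spaces. Two ingredients are taken from Nowik: inserting a generating loop of immersions in a small ball \cite{N1}, and using the degree and the frame to construct regular homotopies which avoid a given ball \cite{N2,N4}. The proof in higher dimensions uses Gromov's convex integration, followed by a two-scale substitution of the kind familiar from homogenization.

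\section{Spaces of immersions}\label{sp}

Throughout, $F$ is a closed connected oriented surface. Until Section \ref{high}, $M$ is a connected oriented 3-manifold without boundary.

A \emph{family} is a continuous map $p\mapsto i_p$ from a compact polyhedron $P$ to a space of immersions, with the $C^\infty$ topology. To \emph{deform} a family is to change it by a homotopy of such maps. When immersions are prescribed near the boundary of the source, all members of a family must agree on a common neighborhood of the boundary.

The \emph{multiplicity} of a map is the largest number of preimages of a point. Maps which are $C^1$ close to a given immersion of a compact manifold are injective on all balls of some fixed radius. So an upper bound on the multiplicity is an open condition on immersions.

A self intersection is \emph{stable} if its sheets are in general position. As in \cite{N4}, a \emph{CE} is a self intersection of one of the following types.
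\begin{itemize}
\item[$E,H$:] Two sheets with a non-degenerate tangency, elliptic or hyperbolic.
\item[$T$:] Three pairwise transverse sheets, the double line of two of them having a quadratic tangency with the third.
\item[$Q$:] Four sheets, any three of which are in general position.
\end{itemize}
Let $I_n$ be the set of immersions with $n$ CEs and no other unstable self intersections, and let
$$I_*=\bigcup_{n\geq 0} I_n .$$
Membership in $I_*$ is a condition at each point of the target separately, and is preserved by diffeomorphisms of source and target. A regular homotopy between stable immersions can be perturbed to lie in $I_0\cup I_1$ (see \cite{HK,Go,N2}). This can be done relative to a neighborhood of the boundary on which the homotopy is constant.

The Smale-Hirsch Theorem \cite{Sm,Hi} states that in positive codimension the differential is a weak homotopy equivalence from the space of immersions to the space of bundle monomorphisms. The same holds for immersions prescribed near the boundary.

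Let $G=GL_3^+(\R)$. Its first four homotopy groups are $\Z/2,\,0,\,\Z,\,\Z/2$. Fix a trivialization of $TM$ and the corresponding metric. The \emph{frame} $\tau(i)$ of an immersion $i$ consists of the isomorphisms $T_wF\oplus\R\to\R^3$ which equal $di$ on $T_wF$ and send $1$ to the positive unit normal. Any other vector on the positive side gives a canonically homotopic frame, and we will not distinguish between these. Since $TF\oplus\R$ is trivial, $i\mapsto(i,\tau(i))$ is a weak homotopy equivalence
\begin{equation}\label{sh}
Imm(F,M)\to Map(F,M)\times Map(F,G).
\end{equation}
Two frames differ by a class in $H^1(F;\Z/2)$, and as $\pi_2(G)=0$, they are homotopic iff this class vanishes.

\section{Families of discs}\label{discs}

Let $D=[-1,1]^2$, $B=[-1,1]^3$ and $e(x,y)=(x,y,0)$. Let $\D$ be the space of immersions $D\to B$ which agree with $e$ near $\pa D$ and map the interior into the interior. By the Smale-Hirsch Theorem, $\pi_r(\D)=\pi_{r+2}(G)$. So $\D$ is connected, $\pi_1(\D)=\Z$ and $\pi_2(\D)=\Z/2$.

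Let $S^1=\R/\Z$ and $J=[\frac13,\frac23]$. Fix a loop $\gamma_\theta$, $\theta\in S^1$, generating $\pi_1(\D)$, such that $\gamma_\theta=e$ for $\theta\notin J$ and $\gamma_\theta\in I_*$ for all $\theta$. Its frames define a map
$$\phi:S^3=(D/\pa D)\wedge S^1\to G$$
which generates $\pi_3(G)$. So $\phi$ lifts to a homotopy equivalence from $S^3$ to the universal covering of $G$. We will build all families of discs from copies of this one loop.

Let $W$ be a compact connected surface with non-empty boundary, immersed in $\R^2$. The immersion gives $W$ local coordinates and a flat metric. A \emph{particle} is a coordinate square $w_0+rD$ in the interior of $W$, with a label $\theta\in S^1$. Let $C(W)$ be the space of finite sets of disjoint particles, where a particle labeled $0$ is deleted. A configuration defines a based map $W/\pa W\to S^3$, which sends $w_0+rv$ to $(v,\theta)$ on each particle and sends everything else to the base point. We use the following theorem of May, Segal and McDuff \cite{Ma,Se,Mc}; see \cite{B} for the version with labels on a manifold.

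\begin{thm}\label{scan}
This map from $C(W)$ to the space of based maps $W/\pa W\to S^3$ is a weak homotopy equivalence.
\end{thm}

Call a particle \emph{active} if its label lies in $[\frac14,\frac34]$, and let $c:P\to C(W)$ be continuous. The configurations whose active particles all have $r>\delta$ form an open set, and these sets cover $C(W)$ as $\delta\to0$. So one $\delta>0$ works for all $c(p)$. The centers of the active particles are then at distance more than $\delta$ from each other and from $\pa W$.

For $\ep<\delta$ define $j^\ep_p:W\to W\times\R$ as follows. For each active particle of $c(p)$, with center $w_0$ and label $\theta$, put
$$j^\ep_p(w_0+\ep v)=(w_0,0)+\ep\,\gamma_\theta(v),\qquad v\in D.$$
Elsewhere put $j_p^\ep(w)=(w,0)$. This is continuous in $p$, since $\gamma_\theta=e$ when $\theta$ is near $\frac14$ or $\frac34$. The boxes $(w_0,0)+\ep B$ are disjoint, and each is entered only by its own square. So $j_p^\ep\in I_*$.

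\begin{lemma}\label{part}
Let $\psi_p:W/\pa W\to G$ be a family of based maps which are trivial on $\pi_1$. There is $c:P\to C(W)$ such that, for all small $\ep$, the family $\tau(j^\ep_p)$ is homotopic to $\psi_p$ relative to $\pa W$.
\end{lemma}

\begin{proof}
The maps $\psi_p$ lift to based maps into the universal covering of $G$, uniquely and so continuously in $p$. By Theorem \ref{scan}, the family $\psi_p$ is therefore homotopic to the composition of $\phi$ with the maps defined by some $c:P\to C(W)$. Particles which are not active contribute nothing to this composition. Shrinking the active particles about their centers to size $\ep$ deforms it to $\tau(j_p^\ep)$.
\end{proof}

Taking $W=D$ and applying the Smale-Hirsch Theorem gives:

\begin{prop}\label{disc}
Every family in $\D$ can be deformed into the path component of $e$ in $\D\cap I_*$.
\end{prop}

The statement about the component holds because all labels of a configuration can be moved to $0$.

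\section{Crossing a double curve}\label{cross}

Not every regular homotopy class contains an embedding, so the particles will have to cross double curves. Simply pushing a particle through another sheet produces self intersections of higher codimension. In this section we replace that motion by one which stays in $I_*$.

Let $R=[-10,10]\times[-2,2]$ with coordinates $x,y$, and let $X=R\times[-10,10]$ with third coordinate $z$. Choose an immersion of the strip $[-10,10]\times[-1,1]$ into the $xz$ plane with the following properties.
\begin{itemize}
\item It is the identity for $|x|\geq6$, and maps the part $|x|\leq 6$ into $[-6,6]^2$.
\item The image of the line $z=0$ has a single kink. That is, it has one transverse double point, and its tangent turns through $2\pi$.
\end{itemize}
Its product with the identity in $y$ is an immersion $\rho:R\times[-1,1]\to X$. Let $b$ be the restriction of $\rho$ to $R=R\times\{0\}$. Let $\K$ be the space of immersions $R\to X$ which agree with $b$ near $\pa R$ and map the interior into the interior, and let $\K_*=\K\cap I_*$.

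For $\theta\in S^1$ and $t\in[-8,8]$, insert $\gamma_\theta$ into the flat rectangle over the square $(t,0)+D$, and compose with $\rho$. This defines $L(\theta,t)\in\K$, and $L(\theta,t)=b$ for $\theta\notin J$. Put $D_\pm=(\pm8,0)+D$ and $B_\pm=(\pm8,0,0)+B$. The boxes $B_\pm$ miss the kink, so $\gamma^\pm=L(\,\cdot\,,\pm8)$ are loops in $\K_*$ based at $b$.

\begin{lemma}\label{free}
The loops $\gamma^-$ and $\gamma^+$ are freely homotopic in $\K_*$.
\end{lemma}

\begin{proof}
Choose isotopies $\Phi_s$ of $X$ and $\Psi_s$ of $R$, starting at the identity and fixed near the boundary, such that $\Phi_1$ and $\Psi_1$ are translation by $16$ in the $x$ direction near $B_-$ and $D_-$ respectively. Let $b'=\Phi_1^{-1}\circ b\circ\Psi_1$. Then $b'$ is stable, agrees with $b$ near $D_-$ and near $\pa R$, and maps only $D_-$ into $B_-$. The loops $\Phi_s^{-1}\circ\gamma^+_\theta\circ\Psi_s$ lie in $\K_*$. They give a free homotopy from $\gamma^+$ to the loop obtained by inserting $\gamma$ into $b'$ over $D_-$.

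Let $A$ be the annulus $R-\operatorname{int}D_-$ and let $Y=X-\operatorname{int}B_-$. We claim that, for a suitable choice of $\Psi_s$, the restrictions of $b$ and $b'$ to $A$ are regularly homotopic in $Y$, keeping a neighborhood of $\pa A$ fixed and the interior in the interior. By the Smale-Hirsch Theorem it is enough to compare the maps and the frames relative to $\pa A$.

Since $Y\simeq S^2$, the maps are homotopic iff they have the same intersection number with the vertical arc $\ell$ from the center of the top of $B_-$ to the top of $X$. For $b$ this number is $0$. For $b'$ it is the intersection number of $\Phi_1(\ell)$ with $b(R)$. The arc $\Phi_1(\ell)$ joins the top of $B_+$ to the top of $X$. Keeping its ends fixed and avoiding the side faces of $X$, we may deform it to a path which goes straight up and then along the top of $X$. This path misses $b(R)$, so the number for $b'$ is also $0$.

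The frames differ by an element of $H^1(A,\pa A;\Z/2)=\Z/2$. If it is non-zero, change $\Psi_s$ by adding one full turn of a disc containing $D_-$. This composes $b'$ with a Dehn twist of $A$. The intersection number is unchanged, and the frame along a spanning arc changes by a full rotation, which is the generator of $\pi_1(G)$. This proves the claim.

Make the regular homotopy of $A$ generic, and combine it with $\gamma_\theta$ over $D_-$. The self intersections of $\gamma_\theta$ lie inside $B_-$ and those of $A$ lie outside, so we obtain a free homotopy in $\K_*$ ending at $\gamma^-$.
\end{proof}

\begin{lemma}\label{ab}
The group $\pi_1(\K_*,b)$ is Abelian.
\end{lemma}

\begin{proof}
The immersion $b$ is a product in the $y$ direction. Given two elements of $\K_*$, rescale the $y$ coordinate in source and target so that the first occupies $-2\leq y\leq0$ and the second $0\leq y\leq2$. Their union is in $\K_*$. This defines a multiplication on $\K_*$ for which $b$ is a homotopy unit, and the fundamental group of an H-space is Abelian.
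\end{proof}

\begin{prop}\label{gate}
There is a homotopy $L_s:S^1\times[-8,8]\to\K$, $0\leq s\leq1$, such that $L_0=L$, the image of $L_1$ lies in $\K_*$, and $L_s(\theta,t)=L(\theta,t)$ whenever $t=\pm8$ or $\theta\notin J$.
\end{prop}

\begin{proof}
Consider $L$ on the rectangle $J\times[-8,8]$. On its four sides we have $\gamma^-$, $\gamma^+$ and twice the constant path at $b$. By Lemmas \ref{free} and \ref{ab}, $\gamma^-$ and $\gamma^+$ are equal in $\pi_1(\K_*,b)$. So the boundary values extend to a map $L_1$ from the rectangle to $\K_*$.

Together $L$ and $L_1$ define an element of $\pi_2(\K)$. Insertion over $D_-$ is a map $\D\to\K$, and by the Smale-Hirsch Theorem it induces an isomorphism $\pi_2(\D)\to\pi_2(\K)$, both groups being $\pi_4(G)=\Z/2$. By Proposition \ref{disc}, the non-zero element is therefore represented by a sphere in the component of $b$ in $\K_*$. Adding this sphere to $L_1$ if necessary, we make $L_1$ homotopic to $L$ relative to the boundary of the rectangle. Extend the homotopy by $b$ for $\theta\notin J$.
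\end{proof}

\section{Aspherical 3-manifolds}\label{asph}

Let $i_p:F\to M$ be a family of immersions which is homotopic, as a family of maps, to a family of constant maps with values $m(p)\in M$. We will deform it into $I_*$. We may assume that $P$ is connected.

We first choose a base immersion. Fix an orientation preserving embedding $\iota:F\times(-1,1)\to\R^3$. The frames $\tau(i_p)$ and $\tau(\iota|_F)$ differ by a class $\alpha\in H^1(F;\Z/2)$ which is independent of $p$.

If $\alpha=0$, let $W$ be the complement of an open disc in $F$, with any orientation preserving immersion in $\R^2$, and put $\iota_\ep=\iota$.

If $\alpha\neq0$, it is dual to a non-separating simple closed curve $a$. Choose $W$, again the complement of an open disc, to be a disc with bands such that $a\cap W$ is the cocore of one band. Choose coordinates $x,y$ on an annular neighborhood of $a$, with $a=\{x=0\}$ and $y$ running around $a$. Immerse $W$ in $\R^2$, preserving orientation, so that near the cocore these are its flat coordinates. For small $\ep$ define
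$$\rho_\ep:F\times[-\ep,\ep]\to F\times(-1,1)$$
to be the inclusion outside the band $|x|\leq10\ep$. In that band let it preserve $y$, and act on $x,z$ as $\rho$ does, rescaled by $\ep$. Put $\iota_\ep=\iota\circ\rho_\ep$.

In both cases let $f^\ep=\iota_\ep|_F$. The kink turns the frame once along each arc crossing $a$, so $\tau(f^\ep)$ and $\tau(i_p)$ are homotopic for each $p$. Varying $\ep$ changes $f^\ep$ by a regular homotopy.

Next we choose the particles. Fix a small $\ep_0$, and a point $w_*\in F-W$ outside the band. Write
$$\tau(i_p)=g(p)\circ\tau(f^{\ep_0})\circ\psi_p,$$
where $g(p)\in G$, and $\psi_p$ is an automorphism of $TF\oplus\R$ which is the identity at $w_*$. After a homotopy, $\psi_p$ is the identity over the whole disc $F-\operatorname{int}W$. In the flat coordinates it is then a family of based maps $W/\pa W\to G$, and by the choice of $a$ these are trivial on $\pi_1$.

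Let $c$ and $j_p^\ep$ be given by Lemma \ref{part}. Extend $j_p^\ep$ over $F-W$ by $w\mapsto(w,0)$. Take $\ep<\ep_0$ so small that the centers of active particles are at distance more than $100\ep$ from each other and from $\pa W$. The differential of $\iota_\ep\circ j_p^\ep$ at $w$ is the differential of $j_p^\ep$, followed by that of $\iota_\ep$ at the point $j^\ep_p(w)$. Sliding this point linearly to $(w,0)$ within its box gives a homotopy of families
\begin{equation}\label{fr}
\tau(\iota_\ep\circ j^\ep_p)\ \simeq\ \tau(f^\ep)\circ\tau(j_p^\ep)\ \simeq\ \tau(f^{\ep_0})\circ\psi_p .
\end{equation}

We now deform $\iota_\ep\circ j_p^\ep$ to a family $f_p$ in $I_*$. If $\alpha=0$ it is already there. Otherwise, consider an active particle with label $\theta$ and center $(x_0,y_0)$, where $|x_0|\leq8\ep$. On the rectangle $(0,y_0)+\ep R$, the immersion $\rho_\ep\circ j_p^\ep$ is a rescaled copy of $L(\theta,x_0/\ep)$, lying in the box $(0,y_0,0)+\ep X$. Replace it by the rescaled copy of $L_s(\theta,x_0/\ep)$ from Proposition \ref{gate}.

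By the choice of $\ep$, the rectangles and boxes belonging to different active particles are disjoint, so we may do this for all such particles at once. The result is continuous in $p$ and $s$, because nothing is changed when $|x_0|=8\ep$ or $\theta\notin J$.

Consider the self intersections at $s=1$. No point of $F$ outside one of these rectangles is mapped into the interior of its box. Inside that box we see a copy of an element of $\K_*$. The box of any other active particle misses the kink, and inside it we see a copy of some $\gamma_\theta$. All remaining self intersections are transverse double points of the kink. Composing with the embedding $\iota$, we obtain the desired family $f_p:F\to\R^3$ in $I_*$.

Finally, we place this family in $M$ by
$$w\mapsto\exp_{m(p)}\big(\eta\, g(p) f_p(w)\big).$$
For small $\eta>0$ this is the composition of $f_p$ with an embedding of a ball, so it lies in $I_*$. As a family of maps it is homotopic to the constants $m(p)$. By (\ref{fr}) its frames are homotopic to $\tau(i_p)$. By (\ref{sh}) it is therefore a deformation of $i_p$.

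When $M$ is aspherical, the null component of the space of based maps $F\to M$ is weakly contractible. Every family of null-homotopic maps is then homotopic to a family of constant maps. We have proved:

\begin{thm}\label{main}
Let $F$ be a closed orientable surface and $M$ an aspherical orientable 3-manifold. Every family of null-homotopic immersions $F\to M$ can be deformed into $I_*$, that is, to a family whose only unstable self intersections are of types $E,H,T,Q$. In an arbitrary orientable 3-manifold, the same holds for every family which is homotopic, as a family of maps, to a family of constant maps.
\end{thm}

\begin{cor}\label{van}
Let $M$ be aspherical and let $\A$ be a regular homotopy class of null-homotopic immersions.
\begin{enumerate}
\item For any $\Sigma\su\A-I_*$, the map $H_*(\A-\Sigma)\to H_*(\A)$ is surjective, with any coefficients.
\item A generic family in $\A$ over a closed manifold of dimension $k\geq2$ has an even number of $(k+3)$-fold points.
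\end{enumerate}
\end{cor}

\begin{proof}
Every homology class is carried by a compact polyhedron, which gives (1). The parity in (2) is invariant under deformation, by transversality and uniform local injectivity. It vanishes for a family of multiplicity at most 4.
\end{proof}

Over a field, (1) says that every class in $H^{k}(\A,\A-\Sigma)$ is the coboundary of a class in $H^{k-1}(\A-\Sigma)$. In other words, every cycle made of strata of codimension $k\geq 2$ has a linking class. For $k=1$ such linking classes are the order one invariants of \cite{N4}, and the analogue of (2) is the parity theorem for quadruple points \cite{MB,N1}.

\section{Other 3-manifolds}

\begin{thm}\label{conv}
Let $M$ be an orientable 3-manifold which is not aspherical, and let $\A$ be a regular homotopy class of null-homotopic immersions $F\to M$. For every $k$ there is a family in $\A$, every deformation of which contains an immersion of multiplicity at least $k$.
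\end{thm}

\begin{proof}
Let $\hM$ be the universal covering, and $\widehat\A$ the regular homotopy class of a lift of an element of $\A$. Deformations lift, and projecting to $M$ does not lower the multiplicity. So it is enough to find the family in $\widehat\A$.

Let $Z\su\hM$ be a point or a properly embedded line, and let $P$ be a closed manifold of dimension $k-\dim Z$. For a generic smooth family over $P$ there are finitely many pairs $(p,\{w_1,\dots,w_k\})$, with distinct $w_r$, such that
$$i_p(w_1)=\dots=i_p(w_k)\in Z.$$
In a generic deformation these pairs form a 1-manifold. It is compact, since by uniform local injectivity the $w_r$ cannot approach each other. So the parity of their number is invariant, and it is enough to find a family for which it is odd.

Assume first that $\pi_2(M)=0$. As $\hM$ is not contractible, it is closed, and $\pi_3(\hM)=H_3(\hM)=\Z$. Let $Z$ be a point. Take $i\in\widehat\A$ missing $Z$, and $k$ disjoint discs in $F$. By the Smale-Hirsch Theorem, for each disc there is a loop of immersions based at $i$, moving only that disc, which sweeps out a generator of $\pi_3(\hM)$. Make these loops generic. Each disc then passes through $Z$ at an odd number of times, transversely and with one point each time. Running the $k$ loops independently gives a family over $(S^1)^k$. A $k$-fold point at $Z$ must use one point from each disc, so the number of pairs is a product of odd numbers.

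Now assume that $\pi_2(M)\neq0$. By the sphere theorem there is an embedded sphere $S\su\hM$ which is not null-homotopic. It separates $\hM$. Neither side is compact, since otherwise $S$ would be null-homologous, and so null-homotopic. Let $Z$ be a properly embedded line crossing $S$ once, transversely.

We may assume that $k\geq2$ is a power of 2. Over the space of unordered $k$-tuples of distinct points in an open square, let $\xi$ be the vector bundle whose fiber is the space of real functions on the $k$-tuple. By a theorem of Fuks \cite{F}, $w_{k-1}(\xi)\neq0$. Mod 2 homology classes are represented by manifolds, so there is a closed $(k-1)$-manifold $P$, mapping to this space, with $w_{k-1}(\xi)[P]=1$.

Take a coordinate box disjoint from $Z$ in which $S$ is the plane $z=1$. Let $i:F\to\hM$ be an immersion which contains a flat square in the plane $z=0$. For $p\in P$, join $i$ to $k$ copies of $S$ by thin vertical tubes at the $k$ points of the square given by $p$. Each tube, together with its punctured copy of $S$, is a disc which replaces a small disc of $F$. These discs can be parametrized continuously in $p$, by moving the puncture to a fixed position by a diffeomorphism of $S$ supported in the box.

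We obtain a family $i_p$. The construction adds $\pm k[S]$ to the homotopy class of $i$ and does not change the homotopy class of its frame. So by (\ref{sh}) we can choose $i$ so that $i_p\in\widehat\A$. We may also assume that $i$ meets $Z$ transversely, in simple points, none of which lies on $S$.

Let $h$ be a small section of $\xi$ over $P$. Near $S\cap Z$, push the copy of $S$ attached at the point $v$ to height $h_p(v)$ in the direction of $Z$. There is now a $k$-fold point on $Z$ precisely when $h_p$ is a constant function. These parameters are the zeros of a section of the quotient of $\xi$ by the constants. For generic $h$ they are transverse, and their number mod 2 is $w_{k-1}(\xi)[P]=1$.
\end{proof}

By Theorems \ref{main} and \ref{conv}, the optimal multiplicity for families of null-homotopic immersions is at most 4 if $M$ is aspherical, and is infinite otherwise.

\section{Higher dimensions}\label{high}

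Let $n<m$ and $d=2m$. Let $K$ be the closed manifold of triples $\kappa=(U,V,A)$, where $U\su V\su\R^d$ are subspaces of dimensions $n$ and $m$, and $A:U\to V$ is a linear isometric embedding. Then
\begin{equation}\label{dim}
d+\dim K\leq 2m+m^2+\frac{m^2}4+\frac{m(m-1)}2<3m^2 .
\end{equation}
We will construct one periodic family of immersions, parametrized by $K$, and use it as the local model for all families.

\begin{lemma}\label{univ}
There is a smooth map $h:(\R^d/\Z^d)\times K\to\R^d$, with $h(u,\kappa)\in V$, such that the maps
$$\Theta_{u,\kappa}:U\to V,\qquad \Theta_{u,\kappa}(v)=v+h(u+v,\kappa),$$
have the following properties.
\begin{enumerate}
\item They are immersions, and the differential of $\Theta_{u,\kappa}$ at $0$ is homotopic to $A$ through injective linear maps $U\to V$, continuously in $(u,\kappa)$.
\item They have multiplicity at most $3m^2$.
\end{enumerate}
\end{lemma}

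\begin{proof}
We use Gromov's convex integration theorem \cite{Gr}, \cite[18.4.1]{EM}: a formal solution of an open ample first order relation is homotopic, through formal solutions, to a true solution. Ample means the following. When the value of a section and its derivative along a tangent hyperplane are fixed, the allowed values of the remaining derivative form a set each of whose components has the whole space as its convex hull.

Regard $h$ as a section of the vector bundle with fiber $V$ over $(\R^d/\Z^d)\times K$, and regard $U$ as a space of tangent vectors to the torus. Our relation is that the inclusion $U\to V$, plus the derivative of $h$ along $U$, be injective. This is open.

If a tangent hyperplane contains $U$, the relation does not involve the remaining derivative. Otherwise we take the remaining derivative along a vector of $U$. The relation then either cannot be satisfied, or requires this derivative to avoid an affine subspace of $V$ of dimension $n-1$. That subspace has codimension at least 2, so the relation is ample. A formal solution is given by the value $0$ and a derivative whose restriction to $U$ is $A$ minus the inclusion. This gives $h$ satisfying (1), and (1) persists under small perturbations.

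Suppose that $\Theta_{u,\kappa}$ takes the same value at distinct points $v_1,\dots,v_r$. Translating $u$, we may assume $v_1=0$. The points $u+v_a$ are distinct in the torus, since if $v_a-v_b\in\Z^d$ then the images of $v_a$ and $v_b$ differ by $v_a-v_b$. So the values of $h$ at these points can be varied independently.

For generic $h$, the $(r-1)m$ equations $\Theta_{u,\kappa}(v_a)=\Theta_{u,\kappa}(0)$ are therefore transverse on the manifold of such $(u,\kappa,v_2,\dots,v_r)$. Its dimension is $d+\dim K+(r-1)n$. By (\ref{dim}) there are no solutions when $r=3m^2+1$.
\end{proof}

\begin{thm}\label{gen}
Let $N$ be a closed $n$-manifold and $M$ an $m$-manifold without boundary, $n<m$. Let $i_p$ and $j_p$ be families of immersions $N\to M$ which are homotopic as families of maps. If every $j_p$ has multiplicity at most $\mu$, then $i_p$ can be deformed to a family of multiplicity at most $3m^2\mu$.
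\end{thm}

\begin{proof}
Immerse $M$ in $\R^d$ and give it the induced metric. Let $u_p:N\to\R^d$ be the composition of $j_p$ with this immersion. For $w\in N$ let $U=du_p(T_wN)$, and let $V\su\R^d$ be the tangent space of $M$ at $j_p(w)$.

By homotopy lifting, the family $di_p$ is homotopic through bundle monomorphisms to a family covering $j_p$. Write the latter at $w$ as $A\circ du_p$, with $A:U\to V$. After a further homotopy, $A$ is isometric and depends smoothly on $w$, with derivatives continuous in $p$. This defines $\kappa_p:N\to K$. Put
$$f_p(w)=\exp_{j_p(w)}\Big(\ep\,h\big(u_p(w)/\ep,\ \kappa_p(w)\big)\Big).$$
As $\ep\to0$, $f_p$ converges uniformly to $j_p$. Viewed in $\R^d$, its differential is
$$df_p(w)=d_0\Theta_{u_p(w)/\ep,\,\kappa_p(w)}\circ du_p(w)+O(\ep),$$
uniformly in $p$ and $w$. By compactness and Lemma \ref{univ}(1), for small $\ep$ the $f_p$ are immersions, and the family $df_p$ is homotopic to $di_p$. By the Smale-Hirsch Theorem, $f_p$ is a deformation of $i_p$.

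Suppose that for a sequence $\ep_\nu\to0$ there are parameters $p_\nu$, and $3m^2\mu+1$ distinct points with the same image under $f_{p_\nu}$. Pass to a subsequence along which $p_\nu\to p$ and the points converge. Their limits have the same image under $j_p$, so there are at most $\mu$ different limits. Hence $r=3m^2+1$ of the points, say $w_\nu^1,\dots,w_\nu^r$, converge to one point $w$.

The images of these points under $j_{p_\nu}$ are within $O(\ep_\nu)$ of each other. Since $j_p$ is an immersion at $w$, so are the points themselves. We may assume that $u_{p_\nu}(w_\nu^1)/\ep_\nu$ converges in the torus to some $u$. In charts around $w$ and $j_p(w)$, magnify by $1/\ep_\nu$ about $w^1_\nu$ and $j_{p_\nu}(w^1_\nu)$. Up to linear changes of coordinates, the magnified maps $f_{p_\nu}$ converge to $\Theta_{u,\kappa_p(w)}$, in the $C^1$ topology on compact sets.

A subsequence of the magnified points converges to $r$ points with the same image. These are distinct, since the limit map is an immersion and the convergence is $C^1$. This contradicts Lemma \ref{univ}(2).
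\end{proof}

\begin{cor}\label{euc}
\begin{enumerate}
\item Any family of immersions of a closed $n$-manifold $N$ into $\R^m$, $n<m$, can be deformed to have multiplicity at most $3m^3/(m-n)$. If $N$ embeds in $\R^m$, the bound may be taken to be $3m^2$.
\item Any family of immersions of $F$ into an aspherical orientable 3-manifold, null-homotopic or not, can be deformed to have multiplicity at most $162$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $j_p$ to be a constant family. A generic immersion has multiplicity at most $m/(m-n)$, and an embedding has multiplicity 1.

For (2), a component of $Map(F,M)$ is aspherical, and its fundamental group is the centralizer of the image of $\pi_1(F)$. So it is weakly equivalent to a covering space of $M$. Up to homotopy, the given family of maps is therefore pulled back from a family over a compact 3-manifold. By (\ref{sh}) we may take the latter to be a generic family of immersions, which has multiplicity at most 6. Now apply Theorem \ref{gen} with $m=3$ and $\mu=6$.
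\end{proof}

The bound must grow with the dimension. This follows by a standard argument from the Koschorke-Sanderson description of multiple points \cite{KS}.

\begin{prop}\label{low}
Let $n\geq2$ and let $q$ be the largest prime not exceeding $n+1$. There is a family of immersions $S^n\to\R^{n+1}$, every deformation of which has a $q$-fold point.
\end{prop}

\begin{proof}
The prime $q$ is odd, and $k=2q-3-n\geq0$ by Bertrand's postulate. The image of the stable $J$-homomorphism in degree $2q-3$ has order divisible by $q$ \cite{A}. The space $SO/SO(q)$ is $2q$-connected after inverting 2. So there is $x\in\pi_{n+k}(SO(n+1))$ whose image under the stable $J$-homomorphism has order divisible by $q$.

By the Smale-Hirsch Theorem, twisting the frame of the round sphere by $x$ gives a family over $S^k$. Its trace
$$S^n\times S^k\to\R^{n+1}\times S^k\su\R^{n+k+1}$$
is a co-oriented immersed hypersurface. Its stable framing is that of an embedded hypersurface, twisted by $x$ on a top cell. So up to sign it represents the image of $x$ in $\pi^s_{n+k}$. This class is unchanged by deformations of the family.

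Let $\Gamma\simeq\Omega^\infty\Sigma^\infty S^1$ be the space of finite configurations in $\R^\infty$ with labels in $S^1$, and $\Gamma_r$ the subspace of configurations of at most $r$ points. By \cite{KS}, the class of a co-oriented hypersurface of multiplicity less than $q$ is represented by a map $S^{n+k+1}\to\Gamma_{q-1}$.

The reduced homology of $\Gamma_r/\Gamma_{r-1}$ is the shifted homology of the symmetric group on $r$ letters with coefficients in the sign representation. It vanishes locally at $q$ for $2\leq r<q$. So the pair $(\Gamma_{q-1},\Gamma_1)$ is acyclic locally at $q$, where $\Gamma_1\simeq S^1$. Write $\Gamma\simeq S^1\times\Gamma'$ with $\Gamma'$ simply connected. By obstruction theory, the map from $\Gamma_{q-1}$ to the localization of $\Gamma'$ at $q$ is null-homotopic. A trace of multiplicity less than $q$ thus represents a class of order prime to $q$, which ours does not.
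\end{proof}

We end by noting what these results leave open. For families of immersed $n$-spheres in $\R^{n+1}$, the optimal multiplicity lies between the prime $q$ and $3(n+1)^2$. For $n=2$, Theorem \ref{main} and Proposition \ref{low} show that it is 3 or 4, and we do not decide which. Also, the inclusion $\A\cap I_*\to\A$ is not a homotopy equivalence. The signed number of $E$ crossings is a homotopy invariant of loops in $I_*$, and it equals $\pm1$ on a small loop around the codimension two stratum $EH$ of \cite{N4}. Theorem \ref{main} says that this smaller space nevertheless carries all families, and it would be interesting to determine its homotopy type.

\end{document}
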